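\documentclass{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dist}{dist}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\eps}{\varepsilon}

\title{On the removal lemma in pairwise connected product spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

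\begin{document}
\maketitle

\begin{abstract}
We prove a removal lemma for arbitrary sets in correlated product spaces with any number of steps.

Let $\cP$ be a distribution on $\Omega_1\times\cdots\times\Omega_\ell$ such that the support of every two-step marginal is a connected bipartite graph. We show that if $S^{(1)}\times\cdots\times S^{(\ell)}$ has probability less than $\delta(\cP,\eps)$ under $\cP^n$, then deleting measure $\eps$ from each set leaves no tuple of $\supp(\cP)^n$. This answers a question of Hązła for all pairwise connected spaces. In particular, for prime $p$ his removal lemma for progressions in $\F_p^n$ with difference in $\{0,1\}^n$ holds without the assumption that the sets are symmetric.
\end{abstract}

\section{Introduction}

A removal lemma says that a structure with few copies of a pattern can be made free of that pattern by a small deletion. In the finite field model such lemmas are known for all systems of linear equations \cite{Gre05,Sha10,KSV12}. Their proofs rely on the fact that the solutions form a group. They do not apply to \emph{restricted progressions} $x,x+d,\ldots,x+(\ell-1)d$ with $d\in\{0,1\}^n$, which are an exponentially small fraction of all progressions. Hązła \cite{Haz20} proved a removal lemma for restricted progressions in sets that are invariant under permutations of coordinates. He asked \cite[Question~5]{Haz20} if a removal lemma holds for all sets and all patterns defined coordinate by coordinate.

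To state the question, let $\Omega_1,\ldots,\Omega_\ell$ be finite sets and let $\cP$ be a distribution on their product, with support $R$ and with marginals $\mu_1,\ldots,\mu_\ell$ of full support. Following \cite{HHM18,Haz20}, we call $\cP$ a \emph{correlated space} with $\ell$ \emph{steps}. A point $x\in R^n$ consists of $\ell$ strings $x^{(j)}\in\Omega_j^n$. The space is \emph{pairwise connected} if, for all $j\ne k$, the projection of $R$ to $\Omega_j\times\Omega_k$ is a connected bipartite graph. Equivalently, no non-constant function on $R$ can be computed from each of two different steps.

We give a positive answer for all such spaces.

\begin{theorem}\label{thm:main}
Let $\cP$ be pairwise connected and $\eps>0$. There exists $\delta=\delta(\cP,\eps)>0$ such that the following holds for every $n$. If sets $S^{(j)}\subseteq\Omega_j^n$ satisfy
\[
\cP^n\big(S^{(1)}\times\cdots\times S^{(\ell)}\big)<\delta\;,
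\]
then there are $T^{(j)}\subseteq S^{(j)}$ with $\mu_j^n(S^{(j)}\setminus T^{(j)})\le\eps$ and
\[
R^n\cap\big(T^{(1)}\times\cdots\times T^{(\ell)}\big)=\emptyset\;.
\]
\end{theorem}

Nothing is assumed about the number of steps, the alphabets, the marginals, or the linear relations satisfied by $R$.

Since every non-zero element generates $\F_p$, restricted progressions of length at most $p$ are pairwise connected. This gives the following corollary. Its case $D=\{0,1\}$, $\ell=p$ is \cite[Theorem~2]{Haz20} for prime modulus, without the symmetry assumption.

\begin{corollary}\label{cor:ap}
Let $p$ be prime, $2\le\ell\le p$, $D\subseteq\F_p$ with $|D|\ge2$, and $\eps>0$. There is $\delta>0$ such that the following holds. If $S^{(1)}\times\cdots\times S^{(\ell)}\subseteq(\F_p^n)^\ell$ contains fewer than $\delta(p|D|)^n$ progressions with difference in $D^n$, then all of them can be destroyed by deleting at most $\eps p^n$ elements from each set.
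\end{corollary}

Suppose that all marginals are equal and $R$ contains the constant tuples. The tuples $(x,\ldots,x)$ with $x\in S$ cannot all be destroyed by small deletions. Hence we also confirm \cite[Conjecture~4]{Haz20} for pairwise connected spaces.

\begin{corollary}\label{cor:same}
If $\cP$ is pairwise connected, has equal marginals and gives positive mass to every constant tuple, then $\cP^n(S\times\cdots\times S)\ge\delta(\cP,\alpha/2\ell)$ for every set $S$ of measure at least $\alpha$.
\end{corollary}

\subsection{Proof idea}

The hypothesis of Theorem~\ref{thm:main} concerns typical tuples, while the conclusion concerns every tuple of $R^n$, including those with very different statistics. The proof has two stages.

First, we show that only three kinds of information about a string matter: a few of its coordinates, real polynomials of bounded degree and variance, and nilsequences. The last kind includes polynomials modulo an integer and polynomial phases with arbitrary real coefficients. We find a nilspace that describes a function under a small amount of noise, turn it into exact polynomial maps on small blocks of coordinates, and glue these maps together.

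Second, we eliminate this information one degree at a time. An \emph{exact} relation between polynomials holds on all of $R^n$, so it cannot distinguish typical tuples from the others. An approximate relation could. We show that every approximate relation becomes exact after a correction by polynomials of bounded variance, each depending on \emph{a single step}. Such a polynomial stays bounded as long as its own step is typical, however atypical the whole tuple may be. In degree zero we are left with Gaussian variables, and there the Lebesgue density theorem finishes the proof.

\subsection{Correlated spaces}

An \emph{integer embedding} of $\cP$ is a tuple of maps $\sigma_j\colon\Omega_j\to\Z$, not all constant, whose sum vanishes on $R$. Restricted progressions with $D=\{0,1\}$ and $\ell\ge3$ have such embeddings. They are the source of the linear equations between weights in \cite{Haz20}. Theorem~\ref{thm:main} allows them, and this is why nilmanifolds, and not only finite groups, appear in its proof.

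We do not settle Hązła's question in full. Our theorem leaves out spaces in which two steps share information, such as restricted corners, or restricted progressions of length $q$ in $\Z_q^n$ for composite $q$. Connectivity is used only once, in Lemma~\ref{lem:control}. Also, the proof is by compactness and gives no explicit bound on $\delta$.

\subsection{Related works}

For two steps, a removal lemma for product graphs was proved by Friedgut and Regev \cite{FR18}. Alekseev and Filmus \cite{AF25} obtained related results on approximate polymorphisms, including the case of all Boolean predicates.

Hązła, Holenstein and Mossel \cite{HHM18} established the conclusion of Corollary~\ref{cor:same} for two steps, and when the correlation between each step and all the others is less than one. For three steps it was proved by Bhangale, Khot, Liu and Minzer \cite{BKLM26} in the absence of integer embeddings, and by Costa \cite{Cos26} in general. Costa's theorem does not need connectivity, so it is not contained in ours.

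Pairwise connectivity is the standard hypothesis in the inverse theorems of Bhangale, Khot, Liu and Minzer, surveyed in \cite{Min26}. They treat three steps, and any number of steps when there is no embedding into an abelian group. The plan of proving a local inverse theorem and then making it global comes from their work.

We use the theory of nilspaces \cite{CS10,Can17,CS23,CGS23,CGS26} and the counting lemma of Green and Tao \cite{GT10} as black boxes. Several other ideas are borrowed. Lemma~\ref{lem:factor} adapts the factorization of polynomial sequences in \cite{GT10}. Nilcharacters and their symbols come from Green, Tao and Ziegler \cite{GTZ12}. The induction in Lemma~\ref{lem:rigid} follows the analysis of Reed--Muller testing in \cite{BKSSZ10}. The decomposition of polynomials into Gaussian variables in Section~\ref{sec:stable} is a soft form of the one in \cite{DS14}. The descent on the degree is modeled on Tao's infinitary proof of hypergraph removal \cite{Tao07}.

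\paragraph{Organization of the paper}
Section~\ref{sec:prelim} contains the notation and the results that we quote. Section~\ref{sec:stable} treats noise stable sets, which already gives Theorem~\ref{thm:main} for two steps. Sections~\ref{sec:local} and~\ref{sec:equi} develop tools for polynomial maps. We prove the inverse theorem in Section~\ref{sec:inverse} and Theorem~\ref{thm:main} in Section~\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

We write $e(t)=e^{2\pi it}$, and $\|t\|$ for the distance from $t$ to $\Z$. We use the Hoeffding decomposition $f=\sum_Sf^{=S}$ and hypercontractivity on finite product spaces, as in \cite{OD14}. A \emph{random set of density $\eta$} contains each coordinate independently with probability $\eta$.

\subsection{Ultraproducts}

We work in an ultraproduct, so $n$ is a nonstandard integer and probabilities are Loeb measures. Alphabets, densities, Lie groups, nilspaces and continuous functions are standard, and ``finite'' means bounded by a standard number. We identify internal functions with their standard parts where these exist, and use Keisler's Fubini theorem without comment. From now on $\cP$ also denotes the Loeb measure of $\cP^n$.

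Throughout, $\cQ$ is the Loeb measure of an arbitrary internal measure on $R^n$ whose $j$-th marginal is at most $\mu_j^n$ for every $j$. Thus a statement about one step that holds $\mu_j^n$-almost everywhere also holds $\cQ$-almost everywhere.

\begin{theorem}\label{thm:limit}
If $\cP$ is pairwise connected and $A_j\subseteq\Omega_j^n$ are measurable sets with $\cP(\prod_jA_j)=0$, then $\cQ(\prod_jA_j)=0$.
\end{theorem}

\begin{proof}[Theorem~\ref{thm:limit} implies Theorem~\ref{thm:main}]
Take a sequence of counterexamples with fixed $\eps$ and $\delta\to0$. Suppose that functions $w_j\ge0$ satisfy $\sum_jw_j(x^{(j)})\ge1$ on $R^n\cap\prod_jS^{(j)}$. Deleting the sets $\{w_j\ge1/\ell\}$ destroys all tuples, so $\sum_j\E w_j>\eps/\ell$. By linear programming duality there is a measure of mass at least $\eps/\ell$ on $R^n\cap\prod_jS^{(j)}$ with marginals at most $\mu_j^n$. The ultraproduct of these measures contradicts Theorem~\ref{thm:limit}.
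\end{proof}

\subsection{Cubes}

Let $(\Omega,\mu)$ be a finite probability space of full support. A \emph{$k$-cube with densities $\eta_1,\ldots,\eta_k$} is sampled as follows. Choose disjoint blocks $I_1,\ldots,I_k$, putting each coordinate independently in $I_a$ with probability $\eta_a$. Choose independent $x,y\in\Omega^n$. For $\omega\in\{0,1\}^k$, let $x^\omega$ agree with $y$ on the blocks with $\omega_a=1$ and with $x$ elsewhere. For bounded $f$, and with $\mathcal C$ denoting conjugation, let
\[
\|f\|_{k}^{2^k}=\lim_{\eta_1,\ldots,\eta_k\to0}\E\prod_\omega\mathcal C^{|\omega|}f(x^\omega)\;.
\]
The expectation is the squared $L^2$ norm of the average over $I_a$ of a product over a face. So it can only increase when a block shrinks, and the limit exists. The Gowers--Cauchy--Schwarz inequality holds as usual.

For internal $U\subseteq[n]$, let $f_{U,x}$ be the function on $\Omega^U$ obtained by fixing the other coordinates according to $x$. Intersecting the blocks with $U$ shows that
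\begin{equation}\label{eq:restrict}
\E_x\|f_{U,x}\|_k^{2^k}\ge\|f\|_k^{2^k}\quad\text{for every }U,\qquad
\E_{U,x}\|f_{U,x}\|_k^{2^k}=\|f\|_k^{2^k}\quad\text{for random }U\;.
\end{equation}

\begin{lemma}\label{lem:control}
If $\cP$ is pairwise connected and $|f_j|\le1$, then $|\E\prod_jf_j(x^{(j)})|\le\min_j\|f_j\|_{\ell-1}$.
\end{lemma}

\begin{proof}
Split $[n]$ uniformly at random into parts $I_2,\ldots,I_\ell$, and condition on the restriction of $x^{(k)}$ to $I_k$ for each $k$. Now $f_k$ does not depend on the remaining randomness in $I_k$. Applying the Cauchy--Schwarz inequality $\ell-1$ times bounds the $2^{\ell-1}$-th power of the correlation by the expectation of a product of $2^{\ell-1}$ copies of $f_1$. In direction $k$ this expectation is the quadratic form of $K_k^{\otimes I_k}$, where $K_k$ is the Markov operator that goes from step $1$ to step $k$ and back.

The operator $K_k$ is positive semidefinite, and by connectivity its non-trivial eigenvalues are at most $1-\kappa$ for some $\kappa>0$. So the form does not decrease if we replace $K_k$ by the operator that resamples with probability $\kappa$. Doing this in each direction gives a cube with densities $\kappa/(\ell-1)$.
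\end{proof}

\subsection{Polynomials and nilsequences}

Fix a letter $o\in\Omega$, and write $o$ also for the constant string. A function $u$ from $\Omega^n$ to an abelian group has a unique expansion $u=\sum_Su_S(x_S)$ in which $u_S$ vanishes whenever one of its arguments is $o$. It is a \emph{polynomial of degree at most $d$} if $u_S=0$ for $|S|>d$. We write $\|u_S\|=\max\|u_S(\cdot)\|$.

A \emph{small polynomial} is an internal real polynomial of finite degree and finite $L^2$ norm. By hypercontractivity these form an algebra. A \emph{rational polynomial} is an internal polynomial of finite degree with values in $\frac1q\Z/\Z$ for a finite $q$.

A \emph{nilmanifold of degree $d$} is $G/\Gamma$, where $G$ is a connected, simply connected nilpotent Lie group with a lattice $\Gamma$ and a filtration $G=G_0=G_1\ge\cdots\ge G_{d+1}=1$ by connected rational subgroups. An internal map $p\colon\Omega^n\to G$ is \emph{polynomial} if $(\log p)_S$ takes values in the Lie algebra $\fg_{|S|}$ for every $S$. By the Baker--Campbell--Hausdorff formula these maps form a group. They send cubes to Host--Kra cubes. A \emph{nilsequence of degree $d$} is a function $\Phi(p(x)\Gamma)$ with $\Phi$ continuous.

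Let $\cZ^0$ be the $\sigma$-algebra generated by the small polynomials. We call its sets \emph{stable}. Let $\cZ^d$ be generated by $\cZ^0$ and the nilsequences of degree $d$. On $\Omega_j^n$ we denote these $\sigma$-algebras by $\cZ_j^d$.

As the noise rate tends to zero, the noise operators converge to the orthogonal projection onto the closure of the small polynomials. This projection is a Markov operator, so it is a conditional expectation. Therefore $\|f\|_1$ is the $L^2$ norm of $\E[f\mid\cZ^0]$. We also have
\begin{equation}\label{eq:easy}
\|f\|_{d+1}=0\implies\E[f\mid\cZ^d]=0\;.
\end{equation}
Indeed, a vertex of a $(d+1)$-cube in $G/\Gamma$ is a continuous function of the other vertices, and a stable function is asymptotically constant on a cube. So \eqref{eq:easy} follows from the Stone--Weierstrass theorem and the Gowers--Cauchy--Schwarz inequality.

\subsection{Nilspaces}

We refer to \cite{CS10,Can17} for the definitions, and use the following facts.

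\begin{enumerate}
\item[(N1)] A compact $k$-step nilspace $Y$ is a tower $Y=Y_k\to\cdots\to Y_0=\{\ast\}$ of principal bundles with compact abelian groups $A_i$. The lifts to $Y_i$ of a cube in $Y_{i-1}$, or of a morphism $\Z^N\to Y_{i-1}$, form a non-empty coset of the group of $A_i$-valued polynomials of degree at most $i$. Morphisms from $\Z^N$ lift through fibrations. Cube sets carry Haar measures of full support. For bounded Borel functions $u_\omega$, the average of $\prod_{\omega\ne0}u_\omega$ over cubes rooted at $y$, called a \emph{convolution}, is continuous in $y$. The nilspace $Y$ is an inverse limit of factors of \emph{finite rank} (all $A_i$ are Lie groups), and there are countably many compact nilspaces of finite rank up to isomorphism.

\item[(N2)] \cite{CS23} Let $(Z_v)$ be random elements of a standard Borel space, indexed by the finitely supported $v\in\{0,1\}^{\mathbb N}$. Suppose that the law is invariant under permutations and reflections of directions, that adjacent vertices are independent, and that the Markov operator between two opposite faces of any cube is an orthogonal projection. This is a \emph{cubic coupling}. Then there are compatible Borel maps $\gamma_k$ to compact $k$-step nilspaces $Y_k$, with $Y_{k-1}$ the canonical factor of $Y_k$, such that $(\gamma_k(Z_v))$ is a Haar random cube. Moreover, the vertices of a $(k+1)$-cube are relatively independent over $\gamma_k$.

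\item[(N3)] \cite{CGS23} Every compact $k$-step nilspace of finite rank is the image under a continuous fibration of a free nilspace $\prod_{i\le k}\mathcal D_i(\Z^{a_i}\times\R^{b_i})$. Here morphisms from $\Z^N$ to $\mathcal D_i(A)$ are the $A$-valued polynomials of degree at most $i$.

\item[(N4)] \cite{CGS26} Every compact $k$-step nilspace of finite rank has an injective continuous morphism into a nilmanifold of degree $k$. (The filtration groups there are connected, and we pass to the universal cover.)
\end{enumerate}

We embed $\Omega^I$ in $\Z^{\Omega\times I}$ by indicator vectors. Cubes go to parallelepipeds, and polynomial maps restrict to polynomial maps.

\subsection{Covering by blocks}

\begin{lemma}\label{lem:cover}
Let $\cB$ be a family of subsets of $[n]$ with positive measure at density $\eta\in(0,1)$.
\begin{enumerate}
\item[(a)] Let $\cA$ have positive measure at density $\eta'<\eta$, and let $I'\subseteq I$ be nested random sets of densities $\eta'$ and $\eta$. With positive probability, $I\in\cB$ and $I'$ is obtained from a member of $\cA$ by deleting finitely many elements.
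\item[(b)] For every $d$ there are a finite set $J$ and a partition of $[n]\setminus J$ into finitely many blocks such that every union of at most $d$ blocks lies in a member of $\cB$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that the families are internal. For (a), sample $A$ conditioned on $\cA$ and $I$ conditioned on $\cB$ one coordinate at a time, using a common uniform threshold at each coordinate. Let $a_i$ and $b_i$ be the conditional probabilities of including $i$. By the chain rule for relative entropy and Pinsker's inequality,
\[
\E\sum_i\big((a_i-\eta')^2+(b_i-\eta)^2\big)
\]
is finite. Up to a constant, this sum bounds $\E|A\setminus I|=\E\sum_i(a_i-b_i)_+$. It also bounds the relative entropy of $(A\cap I,I)$ with respect to a nested random pair. An event of positive probability under a law with finite relative entropy has positive probability under the reference law, so (a) follows.

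By (a), almost every set of density less than $\eta$ lies in a member of $\cB$ after the deletion of finitely many elements. For (b), take a random partition into more than $d/\eta$ blocks.
\end{proof}

\section{Stable Sets}\label{sec:stable}

\begin{proposition}\label{prop:stable}
If $A_j\in\cZ_j^0$ and $\cP(\prod_jA_j)=0$, then $\cQ(\prod_jA_j)=0$.
\end{proposition}

\begin{proof}
Let $V$ be the space of real functions of mean zero on $R$, and let $V_j\subseteq V$ consist of the functions of step $j$. Let $\mathcal H_D$ be the Hilbert space of internal arrays on $[n]^D$ of finite $\ell^2$ norm that vanish on repeated indices, modulo infinitesimals. For $a\in\mathcal H_D$ and $v\in V^{\otimes D}$ put
\[
X(a,v)=\sum_{i_1,\ldots,i_D}a_{i_1\ldots i_D}\,v(x_{i_1},\ldots,x_{i_D})\;.
\]
For $D=1$, call $a$ \emph{irreducible} if it is orthogonal to all basis vectors. For $D\ge2$, call it irreducible if it is orthogonal to all products $b\otimes b'$, for every splitting of the $D$ positions into two non-empty parts. This means that all flattenings of $a$ have infinitesimal operator norm. In particular all influences and contractions of $a$ are infinitesimal. By the invariance principle \cite{Mos10} and the fourth moment theorem \cite{NP05,PT05}, the variables $X(a,v)$ with irreducible $a$ are jointly Gaussian under $\cP$. They are independent of any finitely many coordinates.

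A small polynomial in step $j$ is a constant plus a finite sum of terms $X(a,v)$ with $v\in V_j^{\otimes D}$. If $a$ is the off-diagonal part of $b\otimes b'$, then $X(a,v\otimes v')-X(b,v)X(b',v')$ is a small polynomial of lower degree. By induction on $D$, the $\sigma$-algebra $\cZ_j^0$ is generated by single coordinates of $x^{(j)}$ and by the $X(a,v)$ with $a$ irreducible and $v\in V_j^{\otimes D}$.

Choose a finite set $J$ of coordinates and, for finitely many $D$, finite-dimensional spaces $E_D$ of irreducible arrays that are invariant under permutations of the $D$ positions. Let $G_j$ be the vector of all $X(a,v)$ with $a$ in a basis of $E_D$ and $v$ in a basis of $V_j^{\otimes D}$. Put $G=(G_1,\ldots,G_\ell)$. Arrays orthogonal to $E_D$ give Gaussian variables uncorrelated with $G$. So the remaining generators of $\cZ_j^0$ are independent of $(x_J,G)$, and
\[
h_j:=\E[1_{A_j}\mid x_J^{(j)},G_j]=\E[1_{A_j}\mid x_J,G]\;.
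\]
Let $B_j=\{h_j>1-1/\ell\}$. By the union bound, applied conditionally on $(x_J,G)$, we have $\cP(\prod_jB_j)=0$. The measure of $A_j\setminus B_j$ is as small as we like for suitable $J$ and $E_D$. It remains to show that $\cQ(\prod_jB_j)=0$.

Let $L$ be the linear support of the law of $G$ under $\cP$. We claim that $G\in L$ holds $\cQ$-almost everywhere. A linear form vanishing on $L$ gives small polynomials $u_j$ in step $j$ such that $w=\sum_ju_j$ has infinitesimal $L^2(\cP)$ norm. Each $w^{=S}$ lies in $\sum_jV_j^{\otimes S}$. Using a fixed linear section of the summation map for each value of $|S|$, we can write $w=\sum_jw_j$ identically on $R^n$, where $w_j$ is a polynomial in step $j$ of infinitesimal norm. Each $w_j$ is infinitesimal $\cQ$-almost everywhere, which proves the claim.

For fixed $x_J$, regard $B_j$ as a subset of the $j$-th projection of $L$. For $\cQ$-almost every $x\in\prod_jB_j$, we have $G(x)\in L$ and each $G_j(x)$ is a Lebesgue density point of $B_j$. If such an $x$ existed, most points of a small ball around $G(x)$ in $L$ would lie in $\prod_jB_j$. This contradicts $\cP(\prod_jB_j)=0$.
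\end{proof}

\section{Local Structure}\label{sec:local}

\subsection{Approximate polynomials}

In this subsection $m$ is an ordinary integer and constants do not depend on it. Fix $d$, and let all cubes have densities $1/(d+2)$. For $g\colon\Omega^m\to\R/\Z$ and $k\le d+1$, put
\[
\Delta^kg=\sum_{\omega\in\{0,1\}^k}(-1)^{|\omega|}g(x^\omega)\;,\qquad D_k(g)=\E\|\Delta^kg\|^2\;.
\]

\begin{lemma}\label{lem:rigid}
Let $A$ be $\R/\Z$ or a finite subgroup of it. There are $C,\eps_0>0$ such that:
\begin{enumerate}
\item[(a)] For $k\le d+1$ and $g\colon\Omega^m\to A$, there is an $A$-valued polynomial $q$ of degree less than $k$ with $\E\|g-q\|^2\le CD_k(g)$.
\item[(b)] If $u\colon\Omega^m\to\R/\Z$ has degree at most $d$ and $D_d(u)\le\eps_0$, then $\sum_{|S|=d}\|u_S\|^2\le C$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (a) by induction on $k$, the case $k=0$ being trivial. Let $\dist(g)$ be the minimum of $\E\|g-q\|^2$.

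Lift $g$ to $r\colon\Omega^m\to[-1/2,1/2]$ and put $\delta=\E r^2$. Two distinct vertices of a cube are noisy copies of each other. By hypercontractivity, the probability that $|r|$ exceeds a given constant at two vertices is $O(\delta^{1+\kappa})$ for some $\kappa>0$. If $|r|>2^{-k-2}$ at no more than one vertex, then $|\Delta^kr|\le3/4$, so $|\Delta^kr|\le3\|\Delta^kg\|$. On the other hand,
\[
\E(\Delta^kr)^2=2^k\sum_S\Pr[S\text{ meets all }k\text{ blocks}]\cdot\E(r^{=S})^2\;.
\]
Hence
\begin{equation}\label{eq:high}
\sum_{|S|\ge k}\E(r^{=S})^2\le C\big(D_k(g)+\delta^{1+\kappa}\big)\;.
\end{equation}
We deduce that, for suitable constants $\delta_0$ and $C_0$,
\begin{equation}\label{eq:near}
\dist(g)\le\delta_0\implies\dist(g)\le C_0D_k(g)\;.
\end{equation}
To see this, subtract the nearest polynomial, so that $\delta=\dist(g)$. If $A=\R/\Z$, then $\delta$ is at most the left side of \eqref{eq:high}. If $A$ is finite, use instead that $\Delta^kg\ne0$ when $g$ is non-zero at exactly one vertex.

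Let $g_t$ be $g$ with the coordinates after $t$ fixed according to a string $x$. Let $M_t(x)$ be the conditional expectation of $\|\Delta^kg\|^2$ given that the base vertex agrees with $x$ after $t$. We claim that $D_k(g_t)\le4^kM_t(x)$. Extend each block of a cube in $\Omega^t$ by a random block of later coordinates. In each direction, write the move $(y,x)\to(y',x)$ as the difference of the two moves from $(y,x)$ and from $(y',x)$ to a fresh pair $(y'',z)$. This expresses $\Delta^kg_t$ as a signed sum of $2^k$ terms, each distributed as $\Delta^kg$ under the stated conditioning. The claim follows. Since $M_t$ is a reverse martingale, the maximal inequality gives an $x$ such that
\[
D_k(g_t)\le\eps:=2\cdot4^kD_k(g)\qquad\text{for all }t\;.
\]

For a letter $b$, the same device in a single direction shows that $D_{k-1}(g_t(\cdot,b)-g_{t-1})\le CD_k(g_t)$. Here we condition on coordinate $t$ lying in the last block with prescribed values, an event of constant probability. By induction on $k$, each $g_t(\cdot,b)-g_{t-1}$ is within $O(\eps)$ of a polynomial of degree less than $k-1$. So $\dist(g_{t-1})\le C_0\eps$ implies $\dist(g_t)=O(\eps)$. If $\eps$ is small enough, then \eqref{eq:near} improves this to $\dist(g_t)\le C_0\eps$. Induction on $t$ proves (a) for small $\eps$, and otherwise (a) is trivial.

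For (b), use (a) to subtract a polynomial of lower degree so that $\delta=\E\|u\|^2\le C\eps_0$. We have $D_{d+1}(u)=0$. By \eqref{eq:high}, subtracting the real polynomial $\sum_{|S|\le d}r^{=S}$, of norm at most $\sqrt\delta$, reduces $\delta$ to $C\delta^{1+\kappa}$. Iterating, we find that $u$ is congruent modulo $1$ to a real polynomial of degree at most $d$ and bounded norm. Its coefficients with $|S|=d$ are bounded by a constant times the norms of its Hoeffding components.
\end{proof}

\begin{lemma}\label{lem:tower}
Let $Y$ be a compact nilspace of finite rank and step $k\le d$, with a compatible metric. For every $\theta>0$ there is $\eps>0$ such that the following holds. If $\gamma\colon\Omega^m\to Y$ sends a $(d+1)$-cube to within average distance $\eps$ of the cube set of $Y$, then $\gamma$ is within average distance $\theta$ of the restriction of a morphism $\Z^{\Omega\times[m]}\to Y$.
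\end{lemma}

\begin{proof}
By induction on $k$, the projection of $\gamma$ to $Y_{k-1}$ is close to a morphism. Lift it to a morphism $p$ into $Y$, and choose $g(x)\in A_k$ minimizing the distance from $\gamma(x)$ to $p(x)+g(x)$. If two $(k+1)$-cubes of $Y$ differ by elements of $A_k$, the alternating sum of these elements is zero. By compactness, $\Delta^{k+1}g$ is therefore close to zero with probability close to one. The group $A_k$ is a finite product of circles and finite cyclic groups. By Lemma~\ref{lem:rigid}(a), $g$ is close to a polynomial $q$ of degree at most $k$, and $p+q$ is the required morphism.
\end{proof}

\subsection{The local model}

Let $F$ be an internal map from $\Omega^n$ to a compact metric space $K$.

\begin{lemma}\label{lem:converge}
The joint law of $(F(x^\omega))_{\omega\in\{0,1\}^k}$ converges as $\eta_1,\ldots,\eta_k\to0$.
\end{lemma}

\begin{proof}
Let $M(\eta)=\E\prod_\omega u_\omega(x^\omega)$ for real functions with $|u_\omega|\le1$. It suffices to show that decreasing one density, say $\eta_1$, changes $M$ little when all densities are small. Put
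\[
N(\eta)=\sum_{\tau_2,\ldots,\tau_k\colon\{0,1\}\to\{0,1\}}\E\prod_\omega u_{(0,\tau_2(\omega_2),\ldots,\tau_k(\omega_k))}(x^\omega)\;.
\]
In each direction $a$, this is a sum of squared norms of averages over $I_a$. So $N$ is bounded and monotone in each density, and it converges.

Shrink $I_1$ to $I_1'$, and let $u$ be the product of the $u_\omega(x^\omega)$ over the face $\omega_1=0$. By the Cauchy--Schwarz inequality, the squared change of $M$ is at most $\E(\E_{I_1'}u-\E_{I_1}u)^2$. This is the increase of the term of $N$ in which all $\tau_a$ are the identity. No other term decreases, so it is at most the increase of $N$.
\end{proof}

We obtain a process $(F_\omega)$ indexed by the finitely supported $\omega\in\{0,1\}^{\mathbb N}$. Its law is preserved by permuting, reflecting and deleting directions. It is also preserved by \emph{merging} two directions, that is, restricting to $\omega_a=\omega_b$, since this only adds their densities.

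Call the even directions \emph{spare}. For $v$ supported on the odd directions, let $Z_v=(F_{v+w})_w$, where $w$ is supported on the spare ones. Let $u$ be a bounded function of finitely many entries of $(Z_v)_{v\in\{0,1\}^k}$, and let $u_t$ be its shift in a new direction $t$. The $u_t$ are exchangeable over any entries that do not involve the directions $t$. So their averages over spare $t$ converge in $L^2$ to a function $\Pi u$, and for a new odd direction $t$ we have $\E[u_t\mid(Z_v)_{v\in\{0,1\}^k}]=\Pi u$. By reflection $\Pi$ is self-adjoint, and by merging $\Pi^2=\Pi$.

For $k=0$, the functions in the range of $\Pi$ take the same value at all the $Z_v$. Conditioning on them makes adjacent vertices independent and preserves the other properties. Hence $(Z_v)$ is a mixture of cubic couplings (compare \cite[Section~6]{CS23}). We call them the \emph{components} of $F$. The next lemma transfers information from the components back to $\Omega^n$.

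\begin{lemma}\label{lem:transfer}
Let $Y$ be a compact nilspace of finite rank and $\Psi\colon K\times Y\to\R$ continuous. Suppose that for a non-null set of components there is a Borel map $\gamma$ to $Y$ such that $(\gamma(Z_v))$ is almost surely a cube and $\E\Psi(F_0,\gamma(Z_0))>0$. Then for some density $\eta$, and for a set of pairs $(I,x)$ of positive measure, there is an internal morphism $p\colon\Z^{\Omega\times I}\to Y$ such that $\E_y\Psi(F_{I,x}(y),p(y))$ has positive standard part.
\end{lemma}

\begin{proof}
We may assume that $|\Psi|\le1$ and that the expectations exceed a fixed $\delta>0$. Choose $\theta$ such that moving the second argument by average distance $\theta$ changes the average of $\Psi$ by less than $\delta/8$. Take $\eps$ from Lemma~\ref{lem:tower}, and let $\eps'$ be much smaller than $\eps\delta$.

Fix a countable dense family of simple maps to $Y$ that depend on finitely many entries of $Z_0$ and whose cells have null boundaries. One such map $\gamma'$ satisfies the following on a set of components of positive measure: the average distance of $(\gamma'(Z_v))$ from the cube set is less than $\eps'$, and $\E\Psi(F_0,\gamma'(Z_0))>\delta$. The indicator of this set of components is a function of $Z_0$ that is unchanged by a shift in a new direction. Approximate it very well by the indicator $\iota$ of a set with null boundary that depends on finitely many entries.

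Now go back to small positive densities. Use one block for each spare direction needed by $\gamma'$ and $\iota$, and one further block $I$. Once everything outside $I$ is fixed, $\gamma'$ and $\iota$ become functions of $y\in\Omega^I$. Resampling $y$ is a move in one new direction, and a cube in $\Omega^I$ is a cube in several new directions. So $\iota$ is nearly constant in $y$. Conditioned on $\E_y\iota\ge1/2$, the average distance from the cube set is at most $2\eps'$ and the average of $\Psi$ is at least $\delta/2$. With positive probability the former is at most $\eps$ and the latter at least $\delta/4$. Apply Lemma~\ref{lem:tower}.
\end{proof}

In applications, $(Y,\Psi)$ depends on the component but can be taken from a countable list, so one choice works on a non-null set.

\section{Equidistribution}\label{sec:equi}

Let $u$ be an internal polynomial modulo $1$ of degree at most $d\ge1$, and form the local model of $F=u$. For distinct directions, let $t(a_1,\ldots,a_d)$ be the alternating sum over the corresponding $d$-cube. It does not depend on the base vertex, and it is additive under merging. Before the limit, it depends only on the $d$ blocks and the values on them. The maximal correlation between such data for disjoint tuples of directions tends to zero with the densities. Hence the values of $t$ on disjoint tuples are independent.

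\begin{lemma}\label{lem:rational}
Let $g$ be a rational polynomial of degree at most $d$ with $\|e(g)\|_d>0$. Then, at every point of $\Omega^n$, $g$ is a fixed function of finitely many coordinates and finitely many rational polynomials of degree less than $d$.
\end{lemma}

\begin{proof}
Let $\beta=\E e(t)>0$. By exchangeability and the law of large numbers over disjoint tuples of spare directions, $\E[e(t)\mid Z_0]=\beta$ for a $d$-cube in odd directions. So in almost every component, $\beta e(-F_0)$ is the conditional expectation, given $Z_0$, of a product over the other vertices. By (N2) it is a convolution on the $(d-1)$-step nilspace of the component. Thus $F_0=\bar g(\gamma_{d-1}(Z_0))$ for a continuous function $\bar g$ with finitely many values. This function is defined on a factor $Y$ of finite rank. Its alternating sums vanish on almost all $(d+1)$-cubes, hence on all of them.

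A non-zero polynomial of degree at most $d$ is non-zero with probability at least $\kappa=(\min\mu)^d$. Apply Lemma~\ref{lem:transfer} with $\Psi(a,y)=1[a=\bar g(y)]-1+\kappa$. For a family of sets $I$ of positive measure, there are $x$ and a morphism $p$ such that $g_{I,x}=\bar g\circ p$ with probability more than $1-\kappa$, and therefore everywhere.

Lift $p$ to the free nilspace of (N3). There $\bar g$ depends only on the integer coordinates. It is a polynomial with finitely many values, so it is periodic in them. Hence $g_{I,x}$ is a function of finitely many rational polynomials of degree less than $d$.

Take $J$ and the blocks from Lemma~\ref{lem:cover}(b). If $B\subseteq I$ is a union of at most $d$ blocks, then $\sum_{S\subseteq B,|S|=d}g_S$ differs from a restriction of $g_{I,x}$ to $\Omega^B$ by a rational polynomial of lower degree. By inclusion-exclusion, $\sum_{S\cap J=\emptyset,|S|=d}g_S$ is an integer combination of these sums. The rest of $g$ has degree less than $d$ once $x_J$ is fixed.
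\end{proof}

\begin{lemma}\label{lem:bias}
Let $u$ be an internal polynomial modulo $1$ of degree at most $d$. If $t$ is rational with positive probability, then there are a finite integer $m\ge1$ and a finite set $J$ such that $\sum_{|S|=d,\,S\cap J=\emptyset}\|mu_S\|^2$ is finite.
\end{lemma}

\begin{proof}
Let the $d$ indices of $t$ run over disjoint infinite sets of directions. We show by induction on $k$ that, with positive probability, the array obtained by fixing all but the first $k$ indices is annihilated by a positive integer. For $k=0$ this is the hypothesis.

Let $X_1,X_2,\ldots$ be the slices of this array along the $k$-th index. They are exchangeable elements of a compact abelian group, so they are independent samples from a random measure $\nu$. By merging, $(X_1+X_2,X_3,X_4,\ldots)$ has the same law as $(X_1,X_3,X_4,\ldots)$. Hence $\nu*\nu=\nu$, and by the Kawada--Itô theorem $\nu$ is the Haar measure of a closed subgroup. With positive probability, $\nu$ gives positive mass to the elements annihilated by some fixed integer. These then form a subgroup of finite index, so the support of $\nu$ has finite exponent. This completes the induction.

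For $k=d$ the array contains infinitely many independent copies of $t$. So there is $m$ such that $mt=0$ almost surely. Consequently $D_d(mu_{I,x})\le\eps_0$ for most sets $I$ of a small enough density. Lemma~\ref{lem:rigid}(b) bounds the sum over $S\subseteq I$, and Lemma~\ref{lem:cover}(b) finishes the proof.
\end{proof}

Let $H/\Lambda$ be a nilmanifold. An \emph{$i$-character} is a linear form $\xi$ on $\fh_i$ that is integral on $\log(\Lambda\cap H_i)$ and vanishes on $\fh_{i+1}$ and on $[\fh_a,\fh_{i-a}]$ for $0<a<i$. For $|S|=i$, the map $p\mapsto\xi((\log p)_S)$ is a homomorphism on polynomial maps. We call $p$ \emph{irrational} if
\begin{equation}\label{eq:irrational}
\sum_{|S|=i,\;S\cap J=\emptyset}\big\|\xi((\log p)_S)\big\|^2
\end{equation}
is infinite for every $i\ge1$, every non-zero $i$-character $\xi$ and every finite $J$. This property is not affected by fixing finitely many coordinates, or by passing to a sublattice of finite index.

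A function $\Phi$ on a nilmanifold of degree $d$ has \emph{vertical frequency} $\xi$ if $\Phi(hy)=e(\xi(\log h))\Phi(y)$ for $h\in H_d$.

\begin{lemma}\label{lem:uniform}
Let $p$ be an irrational polynomial map to a nilmanifold $H/\Lambda$ of degree $d$. If $\Phi$ is continuous with non-zero vertical frequency and $g$ is a rational polynomial of degree at most $d$, then $\|\Phi(p\Lambda)e(g)\|_d=0$.
\end{lemma}

\begin{proof}
Form the local model of $F=(p\Lambda,g)$. Fix a typical component, with $d$-step nilspace $Y$. The value $F_0$ is a continuous function of the other vertices of a $(d+1)$-cube. So every continuous function of $F_0$ is a uniform limit of sums of convolutions on $Y$. It follows that $F_0=(\phi,\bar g)(\gamma_d(Z_0))$ for continuous morphisms $\phi$ and $\bar g$. By (N2), it suffices to show that $\Phi(\phi)e(\bar g)$ is orthogonal to every continuous function $w$ on $Y_{d-1}$.

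Choose a random morphism $\psi\colon\Z^k\to Y$ by lifting uniformly through the tower in (N1). Its law is invariant under translations. Restriction to $\{0,1\}^k$, or to the line through a primitive vector, is surjective on each group of polynomials in (N1). So the first restriction is a Haar random cube, and the second has the law of the random morphism for $k=1$.

Take $k=d+1$ and lift $\phi\circ\psi$ to a polynomial map $\Z^k\to H$. A non-zero $i$-character $\xi$, applied to the $i$-th derivatives of this map, gives a symmetric multilinear form $B$ on $\Z^k$. Modulo $1$ and up to sign, $B(e_1,\ldots,e_i)$ is distributed as the variable $t$ of the polynomial $\sum_{|S|=i}\xi((\log p)_S)$. By Lemma~\ref{lem:bias} it is almost surely irrational. By Weyl's theorem, for each $m$ the vectors $v$ with $mB(v,\ldots,v)\in\Z$ have density zero, whereas primitive vectors have positive density. Hence for $k=1$, almost surely, every non-zero $i$-character is irrational on the $i$-th Taylor coefficient of $\phi\circ\psi$.

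Such a sequence is $(A,N)$-irrational in the sense of \cite{GT10} for every $A$ and all large $N$. The counting lemma \cite[Theorem~1.11]{GT10}, for the translation invariant system of forms $a+\omega\cdot h$, says that its $d$-cubes equidistribute in the cube set of $H/\Lambda$, also along any coset of a sublattice. The alternating product of copies of $\Phi$ has integral zero there, because $H_d$ acts on a single vertex. The sequence $\bar g\circ\psi$ is periodic. So the Gowers $U^d[N]$ norm of $\Phi(\phi\circ\psi)e(\bar g\circ\psi)$ tends to zero.

Finally, $w(\psi(a))$ is a continuous function of the values of $\psi$ at the other vertices of any $d$-dimensional parallelepiped at $a$. By the Stone--Weierstrass theorem and the Gowers--Cauchy--Schwarz inequality, its correlation with the previous sequence tends to zero. Averaging over $\psi$ gives the required orthogonality.
\end{proof}

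We now take $\Omega=R$. Let $G/\Gamma$ be a product of $\ell$ nilmanifolds. A polynomial map $R^n\to G$ is \emph{split} if its $j$-th component depends only on step $j$. We call a polynomial map \emph{small} if the coordinates of its logarithm are small polynomials, and \emph{rational} if, in a rational basis, they take values in $\frac1q\Z$ for a finite $q$. Each of these three classes is a group.

\begin{lemma}\label{lem:factor}
Let $p$ be split. There is a finite set $J$ such that, for each fixed value of $x_J$, we have identically
\[
p=\sigma\,p'\rho\;,
\]
where $\sigma,p',\rho$ are split, $\sigma$ is small, $\rho$ is rational, and $p'$ is an irrational polynomial map to a connected rational subgroup $H$ with a rational filtration $H_i\le G_i$.
\end{lemma}

\begin{proof}
Start with $H_i=G_i$ and $p'=p$. Suppose that \eqref{eq:irrational} is finite for $p'$ and some $i$, $\xi$ and $J$. Fix $x_J$. This changes $(\log p')_S$ only by terms in $\fh_{|S|+1}$. For $|S|=i$, write $\xi((\log p')_S)=s_S+t_S$, where $t_S$ is integer-valued and $\sum_S\max|s_S|^2$ is finite.

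Let $\mathcal U$ be the space of functions $R^i\to\fh_i$ that vanish when an argument is $o$ and whose $j$-th component depends only on step $j$. It is a rational subspace, and it contains each $(\log p')_S$. Composition with $\xi$ is a rational linear map $\xi_*\colon\mathcal U\to\R^{R^i}$. Choose a rational linear map $\lambda\colon\R^{R^i}\to\mathcal U$ with $\xi_*\lambda\xi_*=\xi_*$, and put
\[
\sigma_1=\exp\Big(\sum_{|S|=i}(\lambda s_S)^{=S}\Big)\;,\qquad\rho_1=\exp\Big(\sum_{|S|=i}\lambda t_S\Big)\;.
\]
Hoeffding components of a function of one step are functions of that step. So both maps are split. The first is small by orthogonality, and the second is rational.

The map $p''=\sigma_1^{-1}p'\rho_1^{-1}$ satisfies $\xi((\log p'')_S)=0$ for $|S|=i$. Multiplying on the left by a bounded element of $H$ and on the right by an element of $H\cap\Gamma$, we also arrange that $p''(o)=1$. Now $p''$ is polynomial for the filtration in which $\fh_i$ is replaced by $\ker\xi$. This decreases $\sum_i\dim H_i$, so the process ends after finitely many steps on every branch. Let $J$ consist of all the coordinates fixed on some branch.
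\end{proof}

In this factorization, $\rho(x)\Gamma$ depends only on the coordinates of $\log\rho(x)$ modulo a finite integer. So it is a function of finitely many rational polynomials, and it takes finitely many values. They are all fixed by a product sublattice $\Gamma'\le\Gamma$ of finite index. Therefore $p(x)\Gamma$ is a continuous function of $\log\sigma(x)$, of those rational polynomials, and of $p'(x)\Lambda$, where $\Lambda=H\cap\Gamma'$.

\section{The Inverse Theorem}\label{sec:inverse}

\begin{theorem}\label{thm:inverse}
For every bounded $f$ on $\Omega^n$ and $d\ge0$, we have $\|f\|_{d+1}=0$ if and only if $\E[f\mid\cZ^d]=0$.
\end{theorem}

We have already seen the case $d=0$ and one of the implications. For the rest of this section let $d\ge1$, and assume the theorem for $d-1$ and all $n$.

\subsection{Symbols}

A \emph{nilcharacter} is $\chi=\Phi(p\Gamma)$, where $G/\Gamma$ has degree $d$ and $\Phi$ is a continuous map with a vertical frequency into the unit sphere of some $\mathbb C^m$. By a partition of unity, such a $\Phi$ exists for every vertical frequency. Tensor products and conjugates of nilcharacters are nilcharacters. The norm $\|\cdot\|_d$ of a vector-valued function is the maximum over its entries. We call $\chi$ \emph{trivial} if it is $\cZ^{d-1}$-measurable.

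\begin{lemma}\label{lem:symbol}
Let $\chi$ be a nilcharacter.
\begin{enumerate}
\item[(a)] For all $U,x,x'$, the nilcharacter $\chi_{U,x}\otimes\overline{\chi_{U,x'}}$ is trivial.
\item[(b)] Either $\chi$ is trivial or $\E[\chi\mid\cZ^{d-1}]=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), normalize the two restrictions of $p$ to equal $1$ at $o$, using a bounded constant on the left and an element of $\Gamma$ on the right. Their coefficients at $S$ agree modulo $\fg_{|S|+1}$. So together they form a polynomial map for the filtration $\{(g,g')\in G_i^2:g^{-1}g'\in G_{i+1}\}$. The $d$-th group of this filtration is diagonal and acts trivially on the tensor product. Hence that product is a nilsequence of degree $d-1$.

For (b), apply Lemma~\ref{lem:factor} with a single step. By (a), it is enough to prove the dichotomy for each fixed $x_J$. Let $\xi$ be the vertical frequency of $\chi$. If $\xi$ is non-zero on $\fh_d$, then $\chi$ is an $L^2$ limit of sums of products of a bounded stable function and a function as in Lemma~\ref{lem:uniform}. So it is orthogonal to $\cZ^{d-1}$.

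Otherwise write $\log\rho=w+v$, with $v$ in $\fg_d$ and $w$ in a rational complement. The coordinates of $w$ have degree less than $d$, and
\[
\chi=e(\xi(v))\cdot\Phi(\sigma p'\exp(w)\Gamma)\;.
\]
The second factor depends on $p'$ only modulo $H_d$, so it is $\cZ^{d-1}$-measurable. The first factor satisfies the dichotomy by Lemma~\ref{lem:rational} and \eqref{eq:easy}.
\end{proof}

By (b) and the induction hypothesis, $\chi$ is trivial exactly when $\|\chi\|_d>0$. Nilcharacters modulo trivial ones form an abelian group under the tensor product. We write it additively and call its elements \emph{symbols}. For a symbol $\tau$ represented by $\chi$, let $M_\tau$ consist of the sums $\sum_i\chi_iu_i$ with $u_i\in L^2(\cZ^{d-1})$. It does not depend on the representative, since $|\chi|=1$. By (b) and the vertical Fourier expansion, we have an orthogonal decomposition
\begin{equation}\label{eq:graded}
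L^2(\cZ^d)=\bigoplus_\tau M_\tau\;.
\end{equation}
The product of bounded elements of $M_\tau$ and $M_{\tau'}$ lies in $M_{\tau+\tau'}$.

By (a) and \eqref{eq:restrict}, there is a well-defined restriction $\tau\mapsto\tau|_U$ to symbols on $\Omega^U$. Also by \eqref{eq:restrict},
\begin{equation}\label{eq:detect}
\text{if $\tau|_U=0$ with positive probability for a random $U$, then $\tau=0$.}
\end{equation}
This remains true when the coordinates have different densities that are bounded below, as we can pass to a further random subset.

\begin{lemma}\label{lem:blocks}
Let $J$ be finite and let $[n]\setminus J$ be partitioned into finitely many blocks. If $\tau|_B=0$ for every union $B$ of at most $d$ blocks, then $\tau=0$.
\end{lemma}

\begin{proof}
Regard $\tau|_B$ as the symbol of $\chi(x_B,o)$. Suppose that $B$ has more than $d$ blocks, and choose $d+1$ of them. Replacing any subset of these by $o$ gives a $(d+1)$-cube. By (N1), the alternating tensor product of $\Phi$ over a cube of $G/\Gamma$ depends only on the image of that cube in $G/G_d\Gamma$. So the alternating sum of the corresponding symbols is zero. By induction on the number of blocks, $\tau|_B=0$ for all $B$. Finally, the coordinates in $J$ are stable, so $\tau=0$.
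\end{proof}

We need one more lemma, which removes the dependence of a symbol on the fixed coordinates. Write $x^V$ for $x$ with the coordinates in $V$ resampled.

\begin{lemma}\label{lem:class}
Let $\sim$ be a symmetric and transitive relation on a finite product space $\Sigma^n$ that is a countable union of internal relations. If $\Pr[x\sim x^V]>0$ for a random set $V$, then some class has positive measure.
\end{lemma}

\begin{proof}
Let $G_V$ be the set of $x$ for which $x\sim x^V$ has positive conditional probability. On each subcube with free coordinates $V$, this is a countable union of classes of positive measure. Fubini's theorem gives, up to null sets,
\[
G_V\subseteq G_{V'}\quad\text{for }V'\subseteq V\;,\qquad G_V\cap G_{V'}\subseteq G_{V\cup V'}\;.
\]
For the second inclusion, almost every $x\in G_V\cap G_{V'}$ is related with positive probability to a point $x^V\in G_{V'}$, from which we resample $V'$. Also $G_V\subseteq G_{V\cup J}$ holds everywhere for finite $J$.

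For a set of $x$ of positive measure, the family $\{V:x\in G_V\}$ has positive measure. By the first and the last inclusion and Lemma~\ref{lem:cover}(a), almost every such $x$ lies in $G_{V'}$ for almost every $V'$ of density $1/m$, where $m$ is large. Taking a random partition into $m$ blocks, we get that $G_{[n]}$ has positive measure.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:inverse}}

Let $f$ be internal and bounded, with $\|f\|_{d+1}>0$. Let $\Spec(U,x)$ be the set of symbols $\tau$ on $\Omega^U$ for which $f_{U,x}$ is not orthogonal to $M_\tau$. It is countable by \eqref{eq:graded}. By the induction hypothesis, the symbol of $\chi$ belongs to it exactly when $\|f_{U,x}\overline\chi\|_d>0$. So \eqref{eq:restrict} gives:
\begin{equation}\label{eq:spec}
\begin{gathered}
\text{if $\tau\in\Spec(I,x)$ and $U\subseteq I$, then $\tau|_U\in\Spec(U,x')$}\\
\text{with positive probability, where $x'=x^{I\setminus U}$.}
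\end{gathered}
\end{equation}
Whenever we choose a symbol for each member of a family of positive measure, we first pass to an internal subfamily on which $G/\Gamma$ and $\Phi$ are fixed and $p$ is chosen internally. This is possible because countably many pairs $(G/\Gamma,\Phi)$ suffice. All events below are then measurable.

\paragraph{Step 1: local symbols.}
Form the local model of $F=f$. By (N2), in a non-null set of components $F_0$ correlates with a continuous function on a $d$-step factor of finite rank. By Lemma~\ref{lem:transfer} and (N4), $f_{I,x}$ correlates with a nilsequence of degree $d$ for a set of pairs $(I,x)$ of positive measure. Encode $I$ and the values of $x$ outside $I$ by a string $t\in(\Omega\cup\{\ast\})^n$. We obtain symbols $\tau_t\in\Spec(I,x)$ for a set of $t$ of positive measure.

\paragraph{Step 2: removing the fixed coordinates.}
Let $U$ be a random half of $I$. By \eqref{eq:spec}, with positive probability $\tau_t|_U$ lies in the countable set $\Spec(U,x)$. So if $t$ and $t'$ are conditionally independent given $(U,x)$, then $\tau_t|_U=\tau_{t'}|_U$ with positive probability. Fix one of the sets $U$ for which this still holds, and denote this relation between strings outside $U$ by $\sim$.

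Let $V$ be the set of stars of $t$ outside $U$. It is a random set independent of $t'$. Given $t$ and the part of $t'$ outside $V$, the part of $t'$ in $V$ is a fresh sample. Sampling this part twice and using transitivity gives $\Pr[t'\sim(t')^V]>0$. By Lemma~\ref{lem:class}, some class has positive measure. Using \eqref{eq:spec} again, we obtain a family of sets $U$ of positive measure, and symbols $\tau_U$ on $\Omega^U$, such that
\begin{equation}\label{eq:popular}
\Pr_x[\tau_U\in\Spec(U,x)]>0\;.
\end{equation}

\paragraph{Step 3: agreement.}
Say that two members $U,U'$ of this family \emph{agree} if $\tau_U$ and $\tau_{U'}$ have the same restriction to $U\cap U'$. Let $U_0$ be a random half of $U$, and let $U^*$ be a conditionally independent copy of $U$ given $U_0$. By \eqref{eq:spec}, \eqref{eq:popular} and countability, $\tau_U$ and $\tau_{U^*}$ have the same restriction to $U_0$ with positive probability. Given $U$ and $U^*$, the set $U_0$ is a random subset of their intersection. So by \eqref{eq:detect} they agree with positive probability.

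Let $U$ and $U'$ be conditionally independent given $U^*$. If both agree with $U^*$, their symbols coincide on $U\cap U'\cap U^*$. Given $U$ and $U'$, this is a random subset of $U\cap U'$, so almost surely they agree. Fixing a suitable $U^*$, we get a product measure with densities bounded below, and a family $\cB$ of positive measure in which almost all pairs agree. Discard a null set so that each member agrees with almost all members. Then \emph{every} two members agree, by \eqref{eq:detect} applied to their intersection with a random third member.

\paragraph{Step 4: gluing.}
The subsets of members of $\cB$ have positive measure at a small constant density. Take $J$ and the blocks from Lemma~\ref{lem:cover}(b). For a union $B$ of at most $d$ blocks, let $\tau_B=\tau_U|_B$ for any $U\in\cB$ containing $B$. Choose integers $c_B$ such that $\sum_{B\supseteq B'}c_B=1$ for each such union $B'$, and put $\tau=\sum_Bc_B\tau_B$, a symbol on $\Omega^n$. By Möbius inversion,
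\[
\tau|_{B'}=\sum_Bc_B\,\tau_{B\cap B'}=\tau_{B'}\;.
\]
By Lemma~\ref{lem:blocks} applied on $\Omega^U$, we have $\tau|_U=\tau_U$ for every $U\in\cB$.

Let $\chi$ represent $\tau$. By \eqref{eq:popular} and \eqref{eq:spec}, $\|(f\overline\chi)_{U,x}\|_d>0$ for a set of pairs $(U,x)$ of positive measure at a small constant density. By \eqref{eq:restrict}, $\|f\overline\chi\|_d>0$. So an entry of $f\overline\chi$ correlates with $\cZ^{d-1}$, and $f$ correlates with $\cZ^d$. \qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

It remains to prove Theorem~\ref{thm:limit}. For the induction we allow a constraint that involves all the steps together. A function on $R^n$ is \emph{admissible} if it has the form
\[
c(x)=\Psi\big(p(x)\Gamma,\;s(x),\;g(x),\;x_J\big)\;,
\]
where $\Psi\ge0$ is bounded and continuous, $p$ is split, $s$ is a finite list of small polynomials each depending on a single step, $g$ is a finite list of rational polynomials on $R^n$, and $J$ is finite. It is defined wherever $s$ is finite, which is almost everywhere for both $\cP$ and $\cQ$.

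We say that $c$ has \emph{degree $d$} if it can also be written as a bounded continuous function of such a list $s$, finitely many coordinates, and finitely many nilsequences of degree $d$, which need not be split.

\begin{lemma}\label{lem:project}
For every admissible $c$ and $d\ge0$ there is an admissible $c'$ of degree $d$ such that $c'=\E[c\mid\cZ^d]$ holds $\cP$-almost everywhere, and $c'>0$ holds $\cQ$-almost everywhere on $\{c>0\}$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:factor}, and treat each value of the fixed coordinates separately. Since $\sigma$ is split, $c$ becomes a continuous function of $p'\Lambda\in H/\Lambda$, small polynomials in single steps, rational polynomials and finitely many coordinates.

Suppose that it depends on $p'$ only modulo $H_{D+1}$ and that the rational polynomials have degree at most $D$, where $D>d$. Let $W$ be the finite group generated by these polynomials. Their values define a point of the dual group $\widehat W$, and we extend $\Psi$ to all of $\widehat W$. By Lemma~\ref{lem:rational}, the $g\in W$ with $\|e(g)\|_D>0$ form a subgroup $W_0$. Average $\Psi$ over the vertical torus of $H/H_{D+1}\Lambda$ and over the annihilator of $W_0$.

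By Lemma~\ref{lem:uniform} and \eqref{eq:easy}, the Fourier terms that this removes are orthogonal to $\cZ^{D-1}$. What remains depends on $p'$ modulo $H_D$ and on the polynomials in $W_0$. By Lemma~\ref{lem:rational}, the latter are everywhere functions of finitely many coordinates and rational polynomials of degree less than $D$. So the average equals $\E[c\mid\cZ^{D-1}]$ and has the same form with $D-1$ in place of $D$. It is the average of a continuous non-negative function over a compact group, so it is positive wherever that function is.

Repeat until $D=d$. The result is admissible, as $p'$ is split and continuous functions extend from $H/\Lambda$ to $G/\Gamma'$.
\end{proof}

\begin{proposition}\label{prop:descent}
Let $c$ be admissible, let $A_j\in\cZ_j^d$, and put $f_j=1_{A_j}$. If $c\prod_jf_j=0$ holds $\cP$-almost everywhere, then it holds $\cQ$-almost everywhere.
\end{proposition}

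\begin{proof}
We use induction on $d$. By Lemma~\ref{lem:project} we may assume that $c$ has degree $d$. If $d=0$, then $\{c>0\}$ is a countable union of products of stable sets, and Proposition~\ref{prop:stable} applies.

Let $d\ge1$. Multiplying by cutoffs, we may assume that $c$ has compact support in the variables $s$. Let $K$ be the compact dual of the group of symbols on $R^n$. Using \eqref{eq:graded}, let $k\in K$ act on $L^2(\cZ^d)$ by the unitary operator $T_k$ that multiplies $M_\tau$ by $k(\tau)$. On finite sums of bounded elements of the spaces $M_\tau$, it preserves products, conjugation and integrals. So it preserves joint distributions and is an automorphism of $L^\infty(\cZ^d)$. The function $c$ is a uniform limit of such finite sums. Hence for every $\theta>0$ there is a neighborhood $N$ of the identity such that $|T_kc-c|<\theta$ almost everywhere for $k\in N$.

Let $w\ge0$ be a trigonometric polynomial on $K$ with integral one and with at least half of its mass in $N$. Put
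\[
f_j^*=\int_KT_kf_j\cdot w(k)\,dk\;.
\]
By concentrating $w$ near the identity we can make $\E|f_j-f_j^*|$ as small as we like. Applying $T_k$ to the hypothesis gives $T_kc\cdot\prod_jT_kf_j=0$. So for $k\in N$, almost everywhere on $\{c>\theta\}$, one of the indicator functions $T_kf_j$ vanishes. Integrating,
\begin{equation}\label{eq:gap}
\sum_j(1-f_j^*)\ge\frac12\qquad\text{$\cP$-almost everywhere on }\{c>\theta\}\;.
\end{equation}

The norm $\|\cdot\|_d$ of a function of step $j$ is the same on $\Omega_j^n$ and on $R^n$. So distinct symbols on $\Omega_j^n$ remain distinct on $R^n$, and the decomposition \eqref{eq:graded} of $f_j$ on $\Omega_j^n$ is also its decomposition on $R^n$. Therefore $f_j^*$ is a finite sum of nilsequences in step $j$ with bounded $\cZ_j^{d-1}$-measurable coefficients.

Let $\kappa=1/(10\ell)$. By discretizing the coefficients, partition $\Omega_j^n$ into finitely many cells in $\cZ_j^{d-1}$, on each of which $f_j^*$ is within $\kappa$ of a real nilsequence in step $j$. Take one cell $B_j$ for each $j$, with nilsequence $\phi_j$. The function
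\[
\tilde c=(c-\theta)_+\prod_j(\phi_j-1+3\kappa)_+
\]
is admissible. Where $\tilde c\prod_j1_{B_j}>0$, we have $c>\theta$ and $f_j^*>1-4\kappa$ for all $j$. By \eqref{eq:gap}, this set is $\cP$-null. By the induction hypothesis it is $\cQ$-null.

This holds for every choice of cells. So $\cQ$-almost everywhere on $\{c>\theta\}$ there is $j$ with $f_j^*\le1-2\kappa$. Since the marginals of $\cQ$ are at most $\mu_j^n$,
\[
\cQ\Big(\{c>\theta\}\cap\prod_jA_j\Big)\le\frac1{2\kappa}\sum_j\E|f_j-f_j^*|\;.
\]
The right side can be made arbitrarily small. Letting $\theta\to0$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Let $d=\ell-2$ and $h_j=\E[1_{A_j}\mid\cZ_j^d]$. By Theorem~\ref{thm:inverse}, $\|1_{A_j}-h_j\|_{\ell-1}=0$. By Lemma~\ref{lem:control},
\[
\E\prod_jh_j(x^{(j)})=\cP\Big(\prod_jA_j\Big)=0\;.
\]
So the sets $\{h_j>0\}\in\cZ_j^d$ have a $\cP$-null product. By Proposition~\ref{prop:descent} with $c=1$, this product is $\cQ$-null. Each $A_j$ is contained in $\{h_j>0\}$ up to a null set, so $\cQ(\prod_jA_j)=0$.
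\end{proof}

\begin{thebibliography}{BKSSZ10}

\bibitem[AF25]{AF25} Y.~Alekseev and Y.~Filmus. Approximate polymorphisms of predicates. arXiv:2506.12155, 2025.

\bibitem[BKLM26]{BKLM26} A.~Bhangale, S.~Khot, Y.~P. Liu and D.~Minzer. A counting lemma for somewhat restricted 3-APs. arXiv:2608.17365, 2026.

\bibitem[BKSSZ10]{BKSSZ10} A.~Bhattacharyya, S.~Kopparty, G.~Schoenebeck, M.~Sudan and D.~Zuckerman. Optimal testing of Reed--Muller codes. In \emph{FOCS}, 2010.

\bibitem[Can17]{Can17} P.~Candela. Notes on nilspaces: algebraic aspects, and Notes on compact nilspaces. \emph{Discrete Analysis}, 2017.

\bibitem[CGS23]{CGS23} P.~Candela, D.~González-Sánchez and B.~Szegedy. Free nilspaces, double-coset nilspaces, and Gowers norms. arXiv:2305.11233, 2023.

\bibitem[CGS26]{CGS26} P.~Candela, D.~González-Sánchez and B.~Szegedy. A proof of the Jamneshan--Tao conjecture by embedding nilspaces in nilmanifolds. arXiv:2611.17567, 2026.

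\bibitem[Cos26]{Cos26} S.~Costa. Same-set hitting for three positions. arXiv:2612.39308, 2026.

\bibitem[CS10]{CS10} O.~Antolín Camarena and B.~Szegedy. Nilspaces, nilmanifolds and their morphisms. arXiv:1009.3825, 2010.

\bibitem[CS23]{CS23} P.~Candela and B.~Szegedy. Nilspace factors for general uniformity seminorms, cubic exchangeability and limits. \emph{Mem. Amer. Math. Soc.}, 2023. arXiv:1803.08758.

\bibitem[DS14]{DS14} A.~De and R.~A. Servedio. Efficient deterministic approximate counting for low-degree polynomial threshold functions. In \emph{STOC}, 2014.

\bibitem[FR18]{FR18} E.~Friedgut and O.~Regev. Kneser graphs are like Swiss cheese. \emph{Discrete Analysis}, 2018.

\bibitem[Gre05]{Gre05} B.~Green. A Szemerédi-type regularity lemma in abelian groups, with applications. \emph{Geom. Funct. Anal.} 15, 2005.

\bibitem[GT10]{GT10} B.~Green and T.~Tao. An arithmetic regularity lemma, an associated counting lemma, and applications. In \emph{An Irregular Mind}, 2010. Revised version: arXiv:1002.2028.

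\bibitem[GTZ12]{GTZ12} B.~Green, T.~Tao and T.~Ziegler. An inverse theorem for the Gowers $U^{s+1}[N]$-norm. \emph{Ann. of Math.} 176, 2012.

\bibitem[Haz20]{Haz20} J.~Hązła. On arithmetic progressions in symmetric sets in finite field model. \emph{Electron. J. Combin.} 27, 2020.

\bibitem[HHM18]{HHM18} J.~Hązła, T.~Holenstein and E.~Mossel. Product space models of correlation: between noise stability and additive combinatorics. \emph{Discrete Analysis}, 2018.

\bibitem[KSV12]{KSV12} D.~Král', O.~Serra and L.~Vena. A removal lemma for systems of linear equations over finite fields. \emph{Israel J. Math.} 187, 2012.

\bibitem[Min26]{Min26} D.~Minzer. The lens of abelian embeddings. arXiv:2602.22183, 2026.

\bibitem[Mos10]{Mos10} E.~Mossel. Gaussian bounds for noise correlation of functions. \emph{Geom. Funct. Anal.} 19, 2010.

\bibitem[NP05]{NP05} D.~Nualart and G.~Peccati. Central limit theorems for sequences of multiple stochastic integrals. \emph{Ann. Probab.} 33, 2005.

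\bibitem[O'D14]{OD14} R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem[PT05]{PT05} G.~Peccati and C.~A. Tudor. Gaussian limits for vector-valued multiple stochastic integrals. \emph{Séminaire de Probabilités} XXXVIII, 2005.

\bibitem[Sha10]{Sha10} A.~Shapira. A proof of Green's conjecture regarding the removal properties of sets of linear equations. \emph{J. London Math. Soc.} 81, 2010.

\bibitem[Tao07]{Tao07} T.~Tao. A correspondence principle between (hyper)graph theory and probability theory, and the (hyper)graph removal lemma. \emph{J. Anal. Math.} 103, 2007.

\end{thebibliography}

\end{document}
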